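\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Cs}{C$^\ast$}
\newcommand{\IC}{\mathbb C}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ve}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\dist}{dist}

\title[Amenable actions on unital finite simple \Cs-algebras]{Amenable actions of exact groups on unital finite simple \Cs-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L55, Secondary 46L35}
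\keywords{Amenable actions, exact groups, AF-algebras, Choquet simplices.}

\begin{document}
\begin{abstract}
Let $G$ be a locally compact second countable group. We realize every amenable affine action of $G$ on a metrizable Choquet simplex as the action on tracial states induced by an amenable action on a unital classifiable \Cs-algebra. The algebra can be chosen AF exactly when the identity component of $G$ acts trivially on the simplex. Consequently $G$ acts amenably on a unital stably finite classifiable \Cs-algebra if and only if $G$ is exact, and every countable exact group acts amenably on a unital simple AF-algebra. This answers Problem XL of Schafhauser, Tikuisis, and White, which was recently solved for free groups by Suzuki. For discrete $G$, the algebra can instead be given the K-theory of $\IC$, and under the Haagerup property the action is then $\KK^G$-equivalent to $\IC$.
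\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A non-amenable group can act amenably on a simple \Cs-algebra. Since this was discovered in \cite{Suzeq}, amenable actions have become the natural objects of equivariant classification theory. Gabe and Szab\'o \cite{GS} classified the outer ones on Kirchberg algebras. Recently Gardella \cite{Gar} classified strongly outer amenable actions of countable groups with the Haagerup property on unital stably finite classifiable \Cs-algebras. In the latter setting, one would like to know which groups, and which actions on traces, occur at all.

The first stably finite simple examples are due to Suzuki \cite{Suzsf}. In \cite{SuzP} he gave a general construction based on Pimsner algebras and quasi-free flows. It provides an amenable action of any locally compact second countable group on a stably projectionless classifiable \Cs-algebra, and for free groups it provides one which is equivariantly KK-equivalent to $\IC$ (Theorems 8.1 and 8.3 there). The unital case was left open. It appears as Problem D in \cite{GGKNV}, and Problem XL in \cite{STW} asks for a unital example for every countable exact group. Two obstructions are known: if $G$ acts amenably on a unital \Cs-algebra $A$, then $G$ is exact and the action $G\acts \rT(A)$ on the tracial states is amenable \cite{OS}. Very recently Suzuki \cite{SuzF} showed that free groups act amenably on unital simple AF-algebras. His proof is a Baire category argument in a space of subshifts from \cite{FSZ}, and its gluing step uses the Cayley tree. To our knowledge, this is the strongest previous result in the unital case.

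In this article we show that there are no further obstructions on the group or on the trace dynamics. For a locally compact second countable group $G$, we prove that \emph{every amenable affine action of $G$ on a metrizable Choquet simplex $\Delta$ is induced by an amenable action on a unital classifiable \Cs-algebra $A$ with $\rT(A)\cong\Delta$}, and we determine when $A$ can be AF (Theorem \ref{Thm:main}). It follows that \emph{$G$ acts amenably on a unital stably finite classifiable \Cs-algebra if and only if $G$ is exact, and on a unital simple AF-algebra if and only if moreover its identity component is amenable} (Theorem \ref{Thm:exact}). For discrete groups we also control K-theory (Theorem \ref{Thm:Z}). This gives one algebra on which all countable exact groups act amenably, and it extends Theorem 8.3 of \cite{SuzP} to all countable exact groups with the Haagerup property (Theorem \ref{Thm:KK}). We do not determine the full range of the invariant of \cite{Gar}, and we do not control K-theory for non-discrete groups.

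We next describe the construction. Our algebras are inductive limits with diagonal connecting maps, in the spirit of Goodearl \cite{Goo}. Point evaluations are not equivariant, and Proposition D of \cite{GKV} rules out building blocks over a fixed $G$-boundary. We use instead spaces of slowly varying maps $G\to\Delta$, which we call pseudo-orbits. A connecting map cuts $G$ into bounded random pieces, writes a sampled orbit on each piece, and interpolates near the boundaries. Amenability makes the boundaries unlikely. We arrange that the law of the output is almost an affine function of the value of the input at the unit, and this identifies the trace simplex. With small probability we write prescribed patterns instead, and this gives simplicity. For non-discrete groups the randomness is carried by colored nets. The maps between them are only required to be local, with no continuity assumption.

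Several ingredients have antecedents. Pseudo-orbits in $\Prob(\partial\mathbb F_2)$, glued by convex interpolation, are used in \cite{SuzF}. Writing patterns along color classes is a known technique for strongly irreducible subshifts (cf.~\cite{FSZ}). Our random pieces come from correlated sampling (\cite{Bro}, \cite{KT}), and such partitions are familiar in the study of hyperfiniteness (cf.~\cite{Ele}). Lemma \ref{Lem:affine} is related to the characterization of tracial amenability in \cite{GGKNV}.

\subsection*{Notations}
\begin{itemize}
\item $G$ is a locally compact second countable group with unit $e$ and identity component $G_0$. All actions on \Cs-algebras are point-norm continuous.
\item We fix a left Haar measure $|\cdot|$ and a proper left invariant metric $d$ inducing the topology of $G$ \cite{Str}. We write $B(g,t)$ for closed balls and put $B_t:=B(e,t)$.
\item A \emph{$G$-simplex} is a non-empty metrizable Choquet simplex $\Delta$ with a jointly continuous affine $G$-action. We regard $\Delta$ as a norm compact convex subset of a Banach space, of diameter at most $1$.
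\item $\Aff(\Delta)\subset C(\Delta)$ is the space of continuous complex affine functions.
\item $G$ acts on scalar functions by $(g\cdot f)(x):=f(g^{-1}x)$. For a set $J$, it acts on $G\times J$ by left translation in the first variable.
\item \emph{Classifiable} means simple, separable, nuclear, $\cZ$-stable, and satisfying the UCT. Here $\cZ$ is the Jiang--Su algebra.
\end{itemize}

\section{Preliminaries}
\subsection{Amenable actions}\label{sub:ame}
An action on a compact space $X$ is \emph{amenable} if for any compact $K\subset G$ and $\ve>0$ there is a non-negative $m\in C_c(X\times G)$ with
\begin{equation}\label{eq:m}
\int m(x,h)\,dh=1,\qquad \int|m(g^{-1}x,g^{-1}h)-m(x,h)|\,dh<\ve
\end{equation}
for $x\in X$, $g\in K$. This passes to closed invariant subsets and, by integrating $m$, to $\Prob(X)$. The group $G$ is exact if and only if it acts amenably on a non-empty compact space (\cite{AD}, \cite{BCL}). The space can be taken metrizable, as only countably many functions $m$ are needed.

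For a unital $G$-\Cs-algebra $A$ and $\xi\in C_c(G,A)\subset L^2(G,A)$, put $(g\ast\xi)(h):=g\cdot\xi(g^{-1}h)$. By Theorem 3.2 of \cite{OS}, the action is amenable if and only if there is a net $(\xi_i)$ in the unit ball of $L^2(G,A)$ such that $\|\xi_ia-a\xi_i\|\to0$ for $a\in A$ and $\langle\xi_i,g\ast\xi_i\rangle\to1$ uniformly on compact subsets of $G$. We also use the following results from \cite{OS}.
\begin{enumerate}[(i)]
\item Amenability of an action passes to closed subgroups (Corollary 3.4).
\item If $G\acts A$ is amenable and $A$ is unital, then the action on the state space is amenable and $G$ is exact (Proposition 3.5, Corollary 3.6).
\item If an amenable closed normal subgroup $N$ acts trivially on $A$, then $G\acts A$ is amenable if and only if $G/N\acts A$ is (Proposition 3.7).
\end{enumerate}

\subsection{Amenable actions on Choquet simplices}
The next lemma is the only place where $\Delta$ has to be a simplex.

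\begin{Lem}\label{Lem:affine}
Let $\Delta$ be an amenable $G$-simplex. Let $K\subset G$ be compact, let $\fa\subset\Aff(\Delta)$ be finite, and let $\ve>0$. Then there are $S>0$, a finite family $(x_j)_{j\in J}$ in $\Delta$, and a norm continuous affine map $\Delta\ni x\mapsto\mu_x\in L^1(G\times J)$, whose values are probability densities supported in $B_S\times J$, such that
\begin{equation}\label{eq:mu}
\|g\cdot\mu_{g^{-1}x}-\mu_x\|_1<\ve,\qquad
\Bigl|\sum_{j\in J}\int\mu_x(h,j)a(hx_j)\,dh-a(x)\Bigr|<\ve
\end{equation}
for all $g\in K$, $x\in\Delta$, $a\in\fa$.
\end{Lem}
\begin{proof}
Take $m$ as in \eqref{eq:m} for $K$ and $\ve/2$, supported in $\Delta\times B_S$. Choose a finite partition of unity $(u_j)_{j\in J}$ on $\Delta$ and points $x_j$ such that $|a(hx)-a(hx_j)|<\ve/2$ whenever $a\in\fa$, $h\in B_S$, and $u_j(x)>0$. Then
\[\nu_x(h,j):=m(x,h)u_j(h^{-1}x)\]
has all the required properties, with $\ve/2$ in place of $\ve$, except that it need not be affine in $x$.

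By \cite{LL}, $\Delta$ is an inverse limit of finite dimensional simplices $\Delta_n$ with affine surjections $\Delta\to\Delta_n$. Lift the vertices of $\Delta_n$ to $\Delta$, and let $\gamma_n(x)$ be the probability measure on the lifts whose weights are the barycentric coordinates of the image of $x$. Then $\gamma_n\colon\Delta\to\Prob(\Delta)$ is continuous and affine, and the barycenter of $\gamma_n(x)$ tends to $x$ for each $x$.

Let $\omega_x$ be the probability measure on the extreme points of $\Delta$ with barycenter $x$. Any sequence $(\gamma_n)$ with the properties just listed satisfies $\gamma_n(x)\to\omega_x$ weakly. Indeed, this holds for extreme $x$, because $\delta_x$ is then the only probability measure with barycenter $x$. The general case follows from $\gamma_n(x)=\int\gamma_n(x')\,d\omega_x(x')$ and dominated convergence. In particular, for each $g\in G$, we also have $g_\ast\gamma_n(g^{-1}x)\to\omega_x$.

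Put $\mu^n_x:=\int\nu\,d\gamma_n(x)$. This is continuous and affine in $x$. For fixed $g$ and $x$, we obtain the norm limits
\[\mu^n_x\to\int\nu_{x'}\,d\omega_x(x'),\qquad g\cdot\mu^n_{g^{-1}x}\to\int g\cdot\nu_{g^{-1}x'}\,d\omega_x(x').\]
Let $e_n(g,x)$ be the maximum of the left hand sides in \eqref{eq:mu} for $\mu^n$. The functions $(e_n-\ve/2)_+\in C(K\times\Delta)$ are uniformly bounded and tend to $0$ pointwise, hence weakly. Therefore some convex combination of them has norm less than $\ve/2$. The same convex combination of the $\mu^n$ satisfies \eqref{eq:mu}.
\end{proof}

\subsection{Pseudo-orbits}
Let $G$ act on maps $z\colon G\to\Delta$ by $(g\cdot z)(h):=g\,z(g^{-1}h)$. For an integer $r\geq1$, set
\[L_r(z):=\sup\left\{\frac{\|g^{-1}z(h)-g^{-1}z(h')\|}{d(h,h')}: g\in G,\ h,h'\in B(g,r),\ h\neq h'\right\},\]
where $\sup\emptyset:=0$. The function $L_r$ is convex and $G$-invariant, vanishes on constant maps, and increases with $r$. If $L_r(z)<\infty$, then $z$ is continuous, and for $g\in B_r$,
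\begin{equation}\label{eq:slow}
\max\{\|z(g)-z(e)\|,\ \|g^{-1}z(g)-g^{-1}z(e)\|\}\leq L_r(z)d(g,e).
\end{equation}
A \emph{pseudo-orbit} is a map for which $L_r$ is small. Constant maps play the role of true orbits.

\begin{Lem}\label{Lem:interp}
Let $z$ and $z_l$ be maps $G\to\Delta$ with $L_r(z),L_r(z_l)\leq\theta$. Let $\psi_l\colon G\to[0,1]$ be $\eta$-Lipschitz functions with $\psi_l\psi_{l'}=0$ for $l\neq l'$. Then $z':=z+\sum_l\psi_l(z_l-z)$ satisfies $L_r(z')\leq\theta+2\eta$.
\end{Lem}
\begin{proof}
Fix $g$ and $h,h'\in B(g,r)$, and apply the affine map $g^{-1}$ to all values. If at most one $\psi_l$ is non-zero on $\{h,h'\}$, then convexity bounds the distance between the two values of $z'$ by $(\theta+\eta)d(h,h')$. Otherwise $\psi_l(h)>0$ and $\psi_{l'}(h')>0$ for some $l\neq l'$. Both numbers are then at most $\eta d(h,h')$, and comparison with $z$ gives the bound $(\theta+2\eta)d(h,h')$.
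\end{proof}

\section{Simple inductive limits with a prescribed trace simplex}
Fix a $G$-simplex $\Delta$. For each integer $r\geq1$, let $\fB_r$ be a unital commutative $G$-\Cs-algebra, possibly non-separable, and let $\iota_r\colon C(\Delta)\to\fB_r$ be a unital injective $\ast$-homomorphism. We consider two conditions.
\begin{description}
\item[($\diamondsuit1$)] For $F\in C(\Delta)$, one has $\lim_{r\to\infty}\|g\cdot\iota_r(F)-\iota_r(g\cdot F)\|=0$ uniformly on compact subsets of $G$.
\item[($\diamondsuit2$)] For any $r$, finite sets $\fF\subset\fB_r$ and $\fa\subset\Aff(\Delta)$, and $\ve>0$, there are $r'>r$, a unital simple separable nuclear $G$-\Cs-algebra $D$ with a unique tracial state $\tau_D$, a unital $G$-$\ast$-homomorphism $\varphi\colon\fB_r\to\fB_{r'}\otimes D$, and a linear map $\Lambda\colon\fB_r\to\Aff(\Delta)$ such that
\begin{enumerate}[(a)]
\item $\|\Lambda(\iota_r(a))-a\|<\ve$ for $a\in\fa$,
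\item $\|(\id\otimes\tau_D)(\varphi(f))-\iota_{r'}(\Lambda(f))\|<\ve$ for $f\in\fF$,
\item $\|(\chi\otimes\id)(\varphi(f))\|>\|f\|-\ve$ for $f\in\fF$ and all characters $\chi$ of $\fB_{r'}$.
\end{enumerate}
\end{description}
Condition (b) is linear in $f$, and (c) depends only on $|f|$. When checking ($\diamondsuit2$), we may therefore assume that $\fF$ is non-empty and consists of positive contractions. We may also replace $\ve$ by a fixed multiple in the conclusion.

\begin{Prop}\label{Prop:limit}
Assume $(\diamondsuit1)$ and $(\diamondsuit2)$. Then there is a unital equivariant inductive system
\[A_n=C_n\otimes D_{n-1}\otimes\cdots\otimes D_1,\]
with separable unital $G$-\Cs-subalgebras $C_n\subset\fB_{r_n}$ and with $D_n$ supplied by $(\diamondsuit2)$, whose limit $A$ has the following properties.
\begin{enumerate}[\upshape(1)]
\item $A$ is simple.
\item $\rT(A)$ is equivariantly affinely homeomorphic to $\Delta$.
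\item If $G\acts\Delta$ is amenable, then so is $G\acts A$.
\end{enumerate}
If all $\fB_r$ are separable, one can take $C_n=\fB_{r_n}$. If all $\fB_r$ are generated by projections, one can take $C_n$ to be AF.
\end{Prop}
\begin{proof}
For $b\in A_n$, let $E(b)\in C_n$ be obtained by applying the traces of the $D_i$. Define $N(b)\in C_n$ by $\chi(N(b)):=\|(\chi\otimes\id)(b)\|$ for characters $\chi$. We abbreviate $\iota^n:=\iota_{r_n}$ and write $\varphi_{m,n}\colon A_n\to A_m$ for the connecting maps.

Fix a dense sequence $(a_n)$ in $\Aff(\Delta)$. Start with $r_1=1$ and $C_1\supset\iota^1(C(\Delta))$. Once $A_m$ has been constructed, choose a dense sequence $(b_{m,k})_k$ in $A_m$ and put
\begin{align*}
\fa_m&:=\fa_{m-1}\cup\{a_m\}\cup\Lambda_{m-1}(\fF_{m-1})\qquad(\fa_1:=\{a_1\}),\\
\fF_m&:=\iota^m(\fa_m)\cup\{E(b),N(b): b=\varphi_{m,n}(b_{n,k}),\ n,k\leq m\}.
\end{align*}
Applying ($\diamondsuit2$) to $r_m,\fF_m,\fa_m,2^{-m}$ gives $r_{m+1},D_m,\varphi_m,\Lambda_m$. Choose a separable $G$-\Cs-subalgebra $C_{m+1}$ of $\fB_{r_{m+1}}$ with $\iota^{m+1}(C(\Delta))\subset C_{m+1}$ and $\varphi_m(C_m)\subset C_{m+1}\otimes D_m$. Put $\varphi_{m+1,m}:=\varphi_m\otimes\id$. We are free to enlarge each $C_m$, which gives the last two assertions.

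(1) Let $I\subset A$ be a proper ideal, and let $b=\varphi_{m,n}(b_{n,k})$ with $n,k\leq m$. The preimage of $I$ in $A_{m+1}$ is proper, so it lies in the kernel of $\chi\otimes\id$ for some character $\chi$ of $C_{m+1}$. Put $\sigma:=(\chi\otimes\id)\circ\varphi_m\colon C_m\to D_m$. Then the image of $b$ in $A/I$ has norm at least
\[\|(\sigma\otimes\id)(b)\|=\|\sigma(N(b))\|>\|b\|-2^{-m},\]
by (c). Letting $m\to\infty$ shows that $A\to A/I$ is isometric on a dense set. Thus $I=0$.

(2) For $\tau\in\rT(A)$, let $\tau_m$ be the induced state on $C_m$. The trace induced by $\tau$ on $A_m$ is $\tau_m\circ E$. Moreover $\tau_m=\tau_{m+1}\circ\Psi_m$, where $\Psi_m:=(\id\otimes\tau_{D_m})\circ\varphi_m$. Let $x_m(\tau)\in\Delta$ be the barycenter of $\tau_m\circ\iota^m$. By (a) and (b),
\begin{equation}\label{eq:int}
\|\Psi_m(\iota^m(a))-\iota^{m+1}(a)\|<2^{1-m}\quad\text{for }a\in\fa_m.
\end{equation}
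Hence $(x_m)$ converges uniformly to a continuous affine map $x_\infty\colon\rT(A)\to\Delta$, and $|a(x_m(\tau))-a(x_\infty(\tau))|\leq2^{2-m}$ for $a\in\fa_m$. By ($\diamondsuit1$), $x_\infty$ is equivariant.

For $n,k\leq m$, put $f:=E(\varphi_{m,n}(b_{n,k}))$. The value of $\tau$ on the image of $b_{n,k}$ is $\tau_{m+1}(\Psi_m(f))$. By (b) and $\Lambda_m(f)\in\fa_{m+1}$, this is within $3\cdot2^{-m}$ of $\Lambda_m(f)(x_\infty(\tau))$. Thus $x_\infty(\tau)$ determines $\tau$.

Given $x\in\Delta$, choose states $\sigma_m$ on $C_m$ such that $\sigma_m\circ\iota^m$ is evaluation at $x$. The limits of $\sigma_m\circ E\circ\varphi_{m,n}$ along a free ultrafilter in $m$ define $\tau\in\rT(A)$. By \eqref{eq:int}, $|a(x_n(\tau))-a(x)|\leq2^{2-n}$ for $a\in\fa_n$. Hence $x_\infty(\tau)=x$.

(3) Take $m$ as in \eqref{eq:m} for $\Delta$, and regard $\xi:=m^{1/2}$ as an element of $C_c(G,C(\Delta))$. Then $\langle\xi,\xi\rangle=1$ and $\|g\ast\xi-\xi\|\leq\ve^{1/2}$ for $g\in K$. The unit vector $\iota^n\circ\xi\in C_c(G,C_n)$ commutes with $A_n$. Since $\xi$ has compact support and compact range, ($\diamondsuit1$) gives
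\[\lim_{n\to\infty}\sup_{g\in K}\|g\ast(\iota^n\circ\xi)-\iota^n\circ(g\ast\xi)\|=0.\]
The images of these vectors in $C_c(G,A)$ witness amenability.
\end{proof}

\section{Colored pseudo-orbits and local maps}\label{sec:Y}
We now define the algebras $\fB_r$ for general $G$. Let $N_r$ be the largest cardinality of a subset of $B_r$ whose distinct points are at distance at least $1/r$. Let $Y_r$ be the set of maps
\[y=(c,z)\colon G\to\{0,1,\ldots,N_r\}\times\Delta\]
such that $L_r(z)<r^{-2}$ and the set $P_y:=\{g:c(g)\neq0\}$ satisfies the following conditions.
\begin{enumerate}[(Y1)]
\item Distinct points of $P_y$ are at distance at least $1/r$.
\item Every ball $B(g,2/r)$ meets $P_y$.
\item Distinct points $p,p'\in P_y$ with $d(p,p')\leq r$ satisfy $c(p)\neq c(p')$.
\end{enumerate}
We call $c(p)$ the \emph{color} of $p$. The group acts on $Y_r$ by $g\cdot(c,z):=(g\cdot c,g\cdot z)$. We put no topology on $Y_r$.

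Suppose that a colored set satisfies (Y1) and (Y3), and that $p$ is at distance at least $1/r$ from it. Then the set has at most $N_r-1$ points in $B(p,r)$, so $p$ can be added with a color preserving (Y3). In particular, a maximal set satisfying (Y1) can be colored point by point. Thus every constant map occurs as the second coordinate of an element of $Y_r$.

Let $\fB_r$ be the \Cs-algebra of bounded functions $f\colon Y_r\to\IC$ such that
\begin{enumerate}[(B1)]
\item $\|g\cdot f-f\|_\infty\to0$ as $g\to e$,
\item for every $\ve>0$ there is $s>0$ such that $|f(y)-f(y')|<\ve$ whenever $y=y'$ on $B_s$.
\end{enumerate}
This is a $G$-\Cs-algebra. Define $\iota_r(F)(c,z):=F(z(e))$. By \eqref{eq:slow}, $\iota_r$ embeds $C(\Delta)$ into $\fB_r$, and ($\diamondsuit1$) holds.

\begin{Lem}\label{Lem:td}
If $G$ is totally disconnected, then $\fB_r$ is generated by projections.
\end{Lem}
\begin{proof}
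Let $f\in\fB_r$ be real and let $\ve>0$. Take $s$ as in (B2), and a compact open subgroup $K$ with $\|k\cdot f-f\|<\ve$ for $k\in K$. Put
\[f_1(y):=\sup\{f(y'): y'=k\cdot y\text{ on }B_s\text{ for some }k\in K\}.\]
Then $\|f_1-f\|\leq2\ve$, the function $f_1$ is $K$-invariant, and $f_1(y)$ depends only on $y|_{KB_s}$. Hence every bounded function of $f_1$ lies in $\fB_r$. Rounding the values of $f_1$ gives a finite-valued element of $\fB_r$ within $3\ve$ of $f$.
\end{proof}

An equivariant map $\Theta\colon Y_{r'}\to Y_r$ is \emph{local} if $\Theta(y)(e)$ depends only on the restriction of $y$ to some fixed ball. In this case $f\mapsto f\circ\Theta$ is a unital $G$-$\ast$-homomorphism $\fB_r\to\fB_{r'}$.

Let $J$ be a finite set. A \emph{labeling rule} assigns to each $y\in Y_{r'}$ a partially defined map $\lambda_y\colon G\to P_y\times J$. We require that $\lambda_{g\cdot y}(gh)=g\lambda_y(h)$, and that $\lambda_y(e)$ depends only on the restriction of $y$ to some fixed ball. Both requirements include the question of whether the value is defined.

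\begin{Lem}\label{Lem:glue}
Let $r'\geq2r$, $\eta>0$, and $r^{-2}/4\leq\theta<r^{-2}-2\eta$. Let $y_j=(c_j,z_j)$, $j\in J$, be elements of $Y_r$ with $L_r(z_j)\leq\theta$. For $l=(p,j)\in G\times J$, put $y_l=(c_l,z_l):=p\cdot y_j$. Then every labeling rule $\lambda$ gives a local map $\Theta\colon Y_{r'}\to Y_r$ such that, for all $s>0$,
\[\lambda_y\equiv l\text{ on }B_{s+r+4+1/\eta}\quad\Longrightarrow\quad\Theta(y)=y_l\text{ on }B_s.\]
\end{Lem}
\begin{proof}
Fix $y=(c,z)\in Y_{r'}$. We construct $\Theta(y)=(c',z')$. Put
\[\delta_l(g):=\dist(g,G\setminus\lambda_y^{-1}(l))\in[0,\infty],\qquad\delta:=\sup_l\delta_l.\]
These functions are $1$-Lipschitz, and at each point at most one $\delta_l$ is non-zero. Define $z'$ by Lemma \ref{Lem:interp} with $\psi_l:=\min\{1,\eta\delta_l\}$. Since $L_r(z)\leq L_{r'}(z)\leq\theta$, we have $L_r(z')<r^{-2}$.

To define $c'$, first take, for each $l$, all points $p\in P_{y_l}$ with $\delta_l(p)>r$, with their colors $c_l(p)$. Points taken for different labels are at distance greater than $r$. So (Y1) and (Y3) hold. Next perform rounds $k=1,\ldots,N_{r'}$. In round $k$, add every $p\in P_y$ with $c(p)=k$ and $\delta(p)\leq r+3$ whose distance from the points already present is at least $1/r$. Give $p$ the least color not already present in $B(p,r)$. Points added in the same round are at distance greater than $r'$, so (Y1) and (Y3) persist. Put $c':=0$ at all other points.

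We check (Y2). If $\delta_l(g)>r+2$ for some $l$, then a point of $P_{y_l}\cap B(g,2/r)$ was taken at the start. Otherwise choose $p\in P_y$ with $d(g,p)\leq2/r'\leq1/r$. Then $\delta(p)\leq r+3$. So either $p$ was added, or a point within distance $1/r$ of $p$ was already present.

Each of the finitely many steps is equivariant and inspects only a bounded neighborhood. Hence $\Theta$ is local. Finally, $\Theta(y)(g)=y_l(g)$ whenever $\delta_l(g)>\max\{r+3,1/\eta\}$, which gives the last assertion.
\end{proof}

\section{Realization of amenable actions on Choquet simplices}
\begin{Thm}\label{Thm:main}
Let $G$ be a locally compact second countable group and let $\Delta$ be a $G$-simplex. The following conditions are equivalent.
\begin{enumerate}[\upshape(1)]
\item The action $G\acts\Delta$ is amenable.
\item There is an amenable action of $G$ on a unital classifiable \Cs-algebra $A$ such that $\rT(A)$ is equivariantly affinely homeomorphic to $\Delta$.
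\end{enumerate}
When they hold, $A$ can be chosen AF if and only if $G_0$ acts trivially on $\Delta$.
\end{Thm}

The main step is to verify ($\diamondsuit2$). We use the following estimate. Let $f$ be a $[0,1]$-valued random variable. Suppose that $|f-t_l|\leq\ve$ on disjoint events of probabilities $\pi(l)$, where $t_l\in[0,1]$. Then every probability vector $b$ satisfies
\begin{equation}\label{eq:couple}
\Bigl|\mathbb E(f)-\sum_lb(l)t_l\Bigr|\leq\ve+\sum_l(b(l)-\pi(l))_+.
\end{equation}
Indeed, after the mass $\min\{b(l),\pi(l)\}$ is matched for each $l$, the mass left on either side is $\sum_l(b(l)-\pi(l))_+$.

\begin{Prop}\label{Prop:step}
If $G\acts\Delta$ is amenable, then the algebras $\fB_r$ of Section \ref{sec:Y} satisfy $(\diamondsuit2)$, with $D$ a matrix algebra carrying the trivial action.
\end{Prop}
\begin{proof}
Let $r,\fF,\fa$, and $0<\ve<1$ be given, with $0\leq f\leq1$ for $f\in\fF$.

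\emph{Step 1: Constants.}
Take $s$ satisfying (B2) for all $f\in\fF$. For each $f\in\fF$, choose $y_f=(c_f,z_f)\in Y_r$ with $f(y_f)>\|f\|-\ve$. Choose $\theta\in[r^{-2}/4,r^{-2})$ with $L_r(z_f)\leq\theta$ for all $f$, and put
\[\eta:=(r^{-2}-\theta)/3,\qquad R:=s+r+4+1/\eta,\qquad v:=|B_{R+1}|/|B_1|.\]
Apply Lemma \ref{Lem:affine} to $B_{R+1}$, $\fa$, $\ve/v$ to obtain $S$, $(x_j)_{j\in J}$, $\mu$. For $j\in J$, choose $y_j\in Y_r$ whose second coordinate is the constant map $x_j$. Define $\Lambda\colon\fB_r\to\Aff(\Delta)$ by
\[\Lambda(f)(x):=\sum_{j\in J}\int\mu_x(h,j)f(h\cdot y_j)\,dh.\]
Since $\iota_r(a)(h\cdot y_j)=a(hx_j)$, condition (a) holds.

By uniform continuity on compact sets, we can choose an integer $r'\geq2(R+S+2)$ such that
\begin{align}
\|\mu_x-\mu_{x'}\|_1&<\ve/v&&\text{if }\|x-x'\|\leq1/r',\label{eq:r1}\\
|f(h\cdot y_j)-f(h'\cdot y_j)|&<\ve&&\text{if }h\in B_S,\ d(h,h')\leq2/r',\label{eq:r2}
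\end{align}
for all $f\in\fF$ and $j\in J\sqcup\fF$. Fix an integer $M\geq N_{r'}|J|/\ve$. We will apply Lemma \ref{Lem:glue} to the family $(y_j)_{j\in J\sqcup\fF}$.

\emph{Step 2: Weights on labels.}
Let $y=(c,z)\in Y_{r'}$. For $h\in G$, let $p(h)$ be the point of least color in $P_y\cap B(h,2/r')$. It exists and is unique by (Y2) and (Y3), and the map $h\mapsto p(h)$ is Borel. For $u\in G$, let $b_u$ be the push-forward of the probability density $u\cdot\mu_{u^{-1}z(u)}$ under $(h,j)\mapsto(p(h),j)$. Put
\[q_g:=\frac1{|B_1|}\int_{B(g,1)}b_u\,du\qquad(g\in G).\]
This is a probability vector on $(P_y\cap B(g,S+2))\times J$. It is equivariant in $(y,g)$ and depends only on $y|_{B(g,S+3)}$.

For $u\in B_{R+1}$, the inequalities \eqref{eq:mu}, \eqref{eq:slow}, and \eqref{eq:r1} give
\[\|b_u-b_e\|_1\leq\|u\cdot\mu_{u^{-1}z(u)}-\mu_{z(u)}\|_1+\|\mu_{z(u)}-\mu_{z(e)}\|_1\leq2\ve/v.\]
Consequently
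\[\sum_l\sup_{g\in B_R}|q_g(l)-b_e(l)|\leq\frac1{|B_1|}\int_{B_{R+1}}\|b_u-b_e\|_1\,du\leq2\ve.\]
Let $q^-(l)$ and $q^+(l)$ be the infimum and the supremum of $q_g(l)$ over $g\in B_R$. Then
\begin{equation}\label{eq:q}
\sum_lq^-(l)\leq1,\qquad\sum_lq^+(l)\leq1+2\ve,\qquad\sum_l(b_e(l)-q^-(l))_+\leq2\ve.
\end{equation}
All labels contributing to these sums lie in $\mathcal L:=(P_y\cap B_{R+S+2})\times J$. The points of $P_y\cap B_{R+S+2}$ have distinct colors, so $|\mathcal L|\leq N_{r'}|J|\leq\ve M$.

\emph{Step 3: Sampling.}
Put $\Omega:=\{1,\ldots,N_{r'}\}\times J\times\{1,\ldots,M\}$. Say that $(k,j,t)\in\Omega$ is \emph{accepted at $g$ with label $(p,j)$} if $p\in P_y$ has color $k$ and $t\leq Mq_g(p,j)$. There is at most one such $p$, by (Y3). At every $g$ some element is accepted, because $q_g$ has at most $N_{r'}|J|\leq M$ non-zero entries.

Each linear order on $\Omega$ defines a labeling rule: let $\lambda_y(g)$ be the label of the least element accepted at $g$. We call the local maps obtained from these rules by Lemma \ref{Lem:glue} the \emph{sampling maps}.

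Fix $y$ and choose the order uniformly at random. Call an element of $\Omega$ \emph{active} if it is accepted at some point of $B_R$. By \eqref{eq:q}, there are at most $M(1+2\ve)$ active elements. The least of them is uniformly distributed among them. For $l\in\mathcal L$, at least $\lfloor Mq^-(l)\rfloor$ elements are accepted with label $l$ at every point of $B_R$. If the least active element is one of these, then $\lambda_y\equiv l$ on $B_R$. Thus the probability $\pi(l)$ that $\lambda_y\equiv l$ on $B_R$ satisfies
\[\pi(l)\geq\frac{\lfloor Mq^-(l)\rfloor}{M(1+2\ve)}\geq q^-(l)-\frac1M-2\ve q^-(l).\]
It follows that $\sum_l(b_e(l)-\pi(l))_+\leq5\ve$.

On the event that $\lambda_y\equiv l$ on $B_R$, the corresponding map satisfies $\Theta(y)=y_l$ on $B_s$. Hence $|f(\Theta(y))-f(y_l)|<\ve$ for $f\in\fF$. By \eqref{eq:r2}, the sum $\sum_lb_e(l)f(y_l)$ is within $\ve$ of $\Lambda(f)(z(e))$. Now \eqref{eq:couple} gives
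\begin{equation}\label{eq:avg}
|\mathbb E\,f(\Theta(y))-\Lambda(f)(z(e))|\leq7\ve\qquad(f\in\fF,\ y\in Y_{r'}).
\end{equation}

\emph{Step 4: Prescribed patterns.}
For $f\in\fF$ and a color $k\leq N_{r'}$, define a labeling rule as follows. Put $\lambda_y(g):=(p,f)$ if $p\in P_y\cap B(g,R+1)$ has color $k$, and leave it undefined if there is no such $p$. This is unambiguous by (Y3). Let $\Theta_{f,k}$ be the resulting local map.

Given $y$, choose $p\in P_y\cap B_{2/r'}$ and put $k:=c(p)$. Then $\lambda_y\equiv(p,f)$ on $B_R$, so $\Theta_{f,k}(y)=p\cdot y_f$ on $B_s$. By \eqref{eq:r2},
\begin{equation}\label{eq:rare}
f(\Theta_{f,k}(y))>\|f\|-3\ve.
\end{equation}

\emph{Step 5: The connecting map.}
Form a finite list $(\Theta_i)_{i\in I}$ containing each $\Theta_{f,k}$ once, and containing the sampling map of each linear order the same number of times. Take this number so large that the $\Theta_{f,k}$ make up a proportion less than $\ve$ of the list. Define
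\[\varphi\colon\fB_r\to\fB_{r'}\otimes M_{|I|}(\IC),\qquad\varphi(f):=\mathrm{diag}(f\circ\Theta_i)_{i\in I}.\]
By \eqref{eq:avg}, condition (b) holds with $9\ve$. By \eqref{eq:rare}, the element $\max_if\circ\Theta_i\in\fB_{r'}$ is bounded below by $\|f\|-3\ve$. This gives (c) with $4\ve$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
The implication (2) $\Rightarrow$ (1) follows from Section \ref{sub:ame} (ii). Assume (1). Propositions \ref{Prop:limit} and \ref{Prop:step} give an amenable action on a unital simple separable \Cs-algebra with the required action on traces. This algebra is an inductive limit of matrix algebras over commutative \Cs-algebras, so it is nuclear and satisfies the UCT. Tensoring with the trivial action on a UHF algebra makes it $\cZ$-stable and preserves the other properties. This proves (2). When $G$ is totally disconnected, the algebra can be taken AF by Lemma \ref{Lem:td}.

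Suppose now that $G_0$ acts trivially on $\Delta$. Then $G_0$ is amenable by Section \ref{sub:ame} (i), and $G/G_0\acts\Delta$ is amenable by (iii). Apply the totally disconnected case to $G/G_0$ and pull the action back to $G$. It is amenable by (iii).

Conversely, suppose that $A$ is AF. For a projection $p\in A$ and $\tau\in\rT(A)$, the function $g\mapsto\tau(g\cdot p)$ is locally constant, hence constant on $G_0$. Since projections span a dense subspace of $A$, the group $G_0$ acts trivially on $\rT(A)$.
\end{proof}

\section{Projectionless analogue for discrete groups}
For a non-empty metrizable Choquet simplex $\Delta$, let $\cZ_\Delta$ denote the unital classifiable \Cs-algebra with
\[(K_0(\cZ_\Delta),[1],K_1(\cZ_\Delta))\cong(\IZ,1,0),\qquad\rT(\cZ_\Delta)\cong\Delta.\]
It is unique up to isomorphism by the classification theorem (see \cite{CGSTW}), and it has no non-trivial projections.

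\begin{Thm}\label{Thm:Z}
Let $G$ be a countable discrete group and let $\Delta$ be an amenable $G$-simplex. Then there is an amenable action $G\acts\cZ_\Delta$ which induces the given action on $\Delta$, and for which the unital inclusion $\IC\subset\cZ_\Delta$ is a $\KK^H$-equivalence for every finite subgroup $H$. If $G$ has the Haagerup property, this inclusion is a $\KK^G$-equivalence.
\end{Thm}

Here we drop the colorings and take the randomness from a Bernoulli shift. We use counting measure on $G$. The set
\[X_r:=\{z\in\Delta^G:L_r(z)\leq r^{-2}\}\]
is a compact convex metrizable $G$-space. Define $\iota_r\colon C(\Delta)\to C(X_r)$ by $\iota_r(F)(z):=F(z(e))$. Again ($\diamondsuit1$) follows from \eqref{eq:slow}.

\begin{Prop}\label{Prop:stepZ}
The algebras $C(X_r)$ satisfy $(\diamondsuit2)$, with $D$ a Bernoulli shift $\cZ^{\otimes(G\times J')}$ for a finite set $J'$.
\end{Prop}
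\begin{proof}
Let $r,\fF,\fa$, and $0<\ve<1$ be given, with $0\leq f\leq1$ for $f\in\fF$. By uniform continuity, there is $s$ such that $|f(z)-f(z')|<\ve$ for $f\in\fF$ whenever $z=z'$ on $B_s$. Taking convex combinations with a constant map, we find $z_f\in X_r$ with $L_r(z_f)<r^{-2}$ and $f(z_f)>\|f\|-\ve$. Choose $\theta,\eta$ as in Step 1 of the proof of Proposition \ref{Prop:step}, and put $R:=s+1/\eta$.

Apply Lemma \ref{Lem:affine} to $B_R$, $\fa$, $\ve/|B_R|$. For $j\in J$, let $z_j$ be the constant map $x_j$. Put $J':=J\sqcup\fF$, and $z_l:=h\cdot z_j$ for $l=(h,j)\in G\times J'$. The map
\[\Lambda(f)(x):=\sum_{l\in G\times J}\mu_x(l)f(z_l)\]
satisfies (a). Choose an integer $r'\geq\max\{2r,R\}$ such that \eqref{eq:r1} holds with $v=|B_R|$. Put $\kappa:=\ve/(|\fF||B_{2R}|)$.

For $z\in X_{r'}$ and $g\in G$, define weights on $G\times J'$ by
\[q_g(h,j):=\mu_{g^{-1}z(g)}(g^{-1}h,j)\quad(j\in J),\qquad q_g(h,f):=\kappa1_{B(g,R)}(h)\quad(f\in\fF).\]
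Extend $b:=\mu_{z(e)}$ by zero to $G\times J'$. As in Step 2 of that proof, $\|q_g|_{G\times J}-b\|_1\leq2\ve/|B_R|$ for $g\in B_R$. The labels in $G\times\fF$ contribute at most $\ve$ to $\sum_l\max_{g\in B_R}|q_g(l)-b(l)|$. With $q^\pm$ defined as before, we get
\[\sum_lq^+(l)\leq1+3\ve,\qquad\sum_l(b(l)-q^-(l))_+\leq3\ve.\]

Let $W:=[0,1]^{G\times J'}$, with the shift action and the product of Lebesgue measures. The variables $E_l(w):=-\log w_l\in[0,\infty]$ are independent and exponential with mean $1$. For a number $0<\delta\leq\kappa^{1/2}$ to be fixed below, put
\begin{align*}
\sigma_g(l)&:=q_g(l)/(\delta+E_l),\\
\rho_l(g)&:=\min\Bigl\{1,\ \delta^{-1}\bigl(\sigma_g(l)-\max_{l'\neq l}\sigma_g(l')\bigr)_+\Bigr\},\\
\psi_l(g)&:=\min_{h\in G}\bigl(\rho_l(h)+\eta d(g,h)\bigr).
\end{align*}
For fixed $g$, only finitely many labels, independent of $(z,w)$, have non-zero weight. In the last line, only $h\in B(g,1/\eta)$ matter. Hence these quantities are continuous in $(z,w)$. The functions $\psi_l$ are $\eta$-Lipschitz, and they are pairwise orthogonal because $0\leq\psi_l\leq\rho_l$. By Lemma \ref{Lem:interp},
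\[\Phi\colon X_{r'}\times W\to X_r,\qquad\Phi(z,w):=z+\sum_l\psi_l(z_l-z)\]
is a continuous equivariant map. If $\rho_l\equiv1$ on $B_R$, then $\Phi(z,w)=z_l$ on $B_s$.

Fix $z$, and let $\pi(l)$ be the probability that $\rho_l\equiv1$ on $B_R$. This event occurs whenever
\[\frac{q^-(l)}{\delta+E_l}\geq\delta+\max_{l'\neq l}\frac{q^+(l')}{E_{l'}}.\]
The maximum is independent of $E_l$ and has the law of $\bigl(\sum_{l'\neq l}q^+(l')\bigr)/E'$, with $E'$ exponential of mean $1$. Therefore $\pi(l)\geq H_\delta(q^-(l))$, where
\[H_\delta(t):=\mathbb P\Bigl(\frac t{\delta+E}\geq\delta+\frac{1+3\ve-t}{E'}\Bigr)\qquad(0\leq t\leq1)\]
for independent exponential variables $E,E'$ of mean $1$. Each $H_\delta$ is non-decreasing, and $H_\delta(t)\to t/(1+3\ve)$ as $\delta\to0$. Since the limit is continuous, the convergence is uniform. Fix $\delta$ so that the error is at most $\ve/(|B_S||J|)$. This choice does not depend on $z$. Summing over $B_S\times J$ gives $\sum_l(b(l)-\pi(l))_+\leq7\ve$. By \eqref{eq:couple},
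\begin{equation}\label{eq:avgZ}
\Bigl|\int_Wf(\Phi(z,w))\,dw-\Lambda(f)(z(e))\Bigr|\leq8\ve\qquad(f\in\fF,\ z\in X_{r'}).
\end{equation}
Next, for $f\in\fF$, let $w$ be $1$ at the label $l=(e,f)$ and $0$ elsewhere. For $g\in B_R$ we have $\sigma_g(l)=\kappa/\delta\geq\delta$, and all other $\sigma_g(l')$ vanish. Hence $f(\Phi(z,w))>\|f\|-2\ve$ for every $z$.

By Theorem 2.1 of \cite{Ror}, there is a unital embedding $C([0,1])\subset\cZ$ under which the trace restricts to Lebesgue measure. Its tensor power is an equivariant trace-preserving embedding $C(W)\subset D:=\cZ^{\otimes(G\times J')}$. Put
\[\varphi(f):=f\circ\Phi\in C(X_{r'})\otimes C(W)\subset C(X_{r'})\otimes D.\]
Then \eqref{eq:avgZ} gives (b), and the preceding paragraph gives (c), with multiples of $\ve$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Z}]
Apply Proposition \ref{Prop:limit} with $C_n=C(X_{r_n})$, and tensor the resulting system with the trivial action on $\cZ$. The limit $A$ is unital and classifiable. The action on it is amenable, and $\rT(A)\cong\Delta$ equivariantly.

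Let $H<G$ be finite. The convex set $X_r$ has an $H$-fixed point, so it is $H$-equivariantly contractible. For any countable $H$-set $I$, the unital inclusion $\IC\subset\cZ^{\otimes I}$ is a $\KK^H$-equivalence (see the proof of Corollary 2.12 in \cite{KN}, and also \cite{CEKN}). Thus the unital inclusion of $\IC$ into each stage is a $\KK^H$-equivalence. By nuclearity and averaging over $H$, the inductive system is admissible in the sense of Section 2.4 of \cite{MN}. Hence $A$ is its homotopy limit in $\KK^H$, and $\IC\subset A$ is a $\KK^H$-equivalence. The case $H=\{e\}$ shows that $A\cong\cZ_\Delta$.

For a group with the Haagerup property, a morphism which is a $\KK^H$-equivalence for all finite subgroups $H$ is a $\KK^G$-equivalence (\cite{HK} and Theorem 8.5 of \cite{MN}). This proves the last assertion.
\end{proof}

\section{Applications}
We first determine the groups which act amenably on unital finite simple \Cs-algebras.

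\begin{Thm}\label{Thm:exact}
Let $G$ be a locally compact second countable group.
\begin{enumerate}[\upshape(1)]
\item $G$ admits an amenable action on a unital stably finite classifiable \Cs-algebra if and only if $G$ is exact.
\item $G$ admits an amenable action on a unital simple AF-algebra if and only if $G$ is exact and $G_0$ is amenable.
\end{enumerate}
In particular, every countable exact group acts amenably on a unital simple AF-algebra.
\end{Thm}
\begin{proof}
Exactness is necessary by Section \ref{sub:ame} (ii). If $G$ acts amenably on a unital AF-algebra $A$, then $G_0$ acts both trivially and amenably on $\rT(A)\neq\emptyset$. So $G_0$ is amenable.

Conversely, let $G$ be exact, and take an amenable action on a non-empty compact metrizable space $X$. Apply Theorem \ref{Thm:main} to $\Prob(X)$. The resulting algebra is simple and has a tracial state, so it is stably finite. This proves (1).

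If $G_0$ is amenable, then the $G_0$-invariant measures form a non-empty Choquet simplex $\Delta\subset\Prob(X)$ (see \cite{Phe}). It is closed, and it is $G$-invariant because $G_0$ is normal. Thus it is an amenable $G$-simplex on which $G_0$ acts trivially. Theorem \ref{Thm:main} now gives (2).
\end{proof}

For discrete groups, the algebra can be chosen independently of the group.

\begin{Thm}\label{Thm:KK}
Let $X$ be the Cantor set. Every countable exact group $G$ acts amenably on $\cZ_{\Prob(X)}$. If $G$ also has the Haagerup property, the action can be chosen $\KK^G$-equivalent to $\IC$. In this case $G$ also has an amenable action, $\KK^G$-equivalent to $\IC$, on a stably projectionless classifiable \Cs-algebra with a tracial state.
\end{Thm}
\begin{proof}
Every compact metrizable $G$-space is a factor of an action on the Cantor set, and amenability passes to extensions. So $G$ acts amenably on $X$, and Theorem \ref{Thm:Z} applies to $\Prob(X)$. For the last assertion, tensor with the trivial action on $\cZ_0$, the monotracial stably projectionless classifiable \Cs-algebra which is KK-equivalent to $\IC$ \cite{GL}.
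\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} C.~Anantharaman-Delaroche, \emph{Amenability and exactness for dynamical systems and their \Cs-algebras}, Trans. Amer. Math. Soc. 354 (2002), 4153--4178.
\bibitem{Bro} A.~Z.~Broder, \emph{On the resemblance and containment of documents}, Compression and Complexity of Sequences 1997, IEEE, 21--29.
\bibitem{BCL} J.~Brodzki, C.~Cave, K.~Li, \emph{Exactness of locally compact groups}, Adv. Math. 312 (2017), 209--233.
\bibitem{CGSTW} J.~Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis, S.~White, \emph{Classifying $\ast$-homomorphisms I: unital simple nuclear \Cs-algebras}, arXiv:2307.06480.
\bibitem{CEKN} S.~Chakraborty, S.~Echterhoff, J.~Kranz, S.~Nishikawa, \emph{K-theory of non-commutative Bernoulli shifts}, arXiv:2210.09209.
\bibitem{Ele} G.~Elek, \emph{Uniform hyperfiniteness}, arXiv:2008.10595.
\bibitem{FSZ} J.~Frisch, B.~Seward, A.~Zucker, \emph{Minimal subdynamics and minimal flows without characteristic measures}, arXiv:2203.04875.
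\bibitem{GS} J.~Gabe, G.~Szab\'o, \emph{The dynamical Kirchberg--Phillips theorem}, Acta Math. 232 (2024), 1--77.
\bibitem{Gar} E.~Gardella, \emph{A classification theorem for amenable, strongly outer actions}, arXiv:2612.11494.
\bibitem{GGKNV} E.~Gardella, S.~Geffen, J.~Kranz, P.~Naryshkin, A.~Vaccaro, \emph{Tracially amenable actions and purely infinite crossed products}, arXiv:2211.16872.
\bibitem{GKV} E.~Gardella, J.~Kranz, A.~Vaccaro, \emph{Actions on classifiable \Cs-algebras without equivariant property (SI)}, Bull. Lond. Math. Soc. 56 (2024), 3623--3633.
\bibitem{GL} G.~Gong, H.~Lin, \emph{On classification of non-unital amenable simple \Cs-algebras, II}, J. Geom. Phys. 158 (2020), 103865.
\bibitem{Goo} K.~R.~Goodearl, \emph{Notes on a class of simple \Cs-algebras with real rank zero}, Publ. Mat. 36 (1992), 637--654.
\bibitem{HK} N.~Higson, G.~Kasparov, \emph{E-theory and KK-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001), 23--74.
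\bibitem{KT} J.~Kleinberg, \'E.~Tardos, \emph{Approximation algorithms for classification problems with pairwise relationships}, J. ACM 49 (2002), 616--639.
\bibitem{KN} J.~Kranz, S.~Nishikawa, \emph{Equivariant KK-theory of Bernoulli shifts on \Cs-algebras with approximately inner flip}, arXiv:2210.00061.
\bibitem{LL} A.~J.~Lazar, J.~Lindenstrauss, \emph{Banach spaces whose duals are $L_1$ spaces and their representing matrices}, Acta Math. 126 (1971), 165--193.
\bibitem{MN} R.~Meyer, R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006), 209--259.
\bibitem{OS} N.~Ozawa, Y.~Suzuki, \emph{On characterizations of amenable \Cs-dynamical systems and new examples}, Selecta Math. 27 (2021), article 92.
\bibitem{Phe} R.~R.~Phelps, \emph{Lectures on Choquet's theorem}, 2nd ed., Lecture Notes in Math. 1757, Springer, 2001.
\bibitem{Ror} M.~R{\o}rdam, \emph{The stable and the real rank of $\cZ$-absorbing \Cs-algebras}, Internat. J. Math. 15 (2004), 1065--1084.
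\bibitem{STW} C.~Schafhauser, A.~Tikuisis, S.~White, \emph{Nuclear \Cs-algebras: 99 problems}, arXiv:2506.10902.
\bibitem{Str} R.~A.~Struble, \emph{Metrics in locally compact groups}, Compositio Math. 28 (1974), 217--222.
\bibitem{Suzeq} Y.~Suzuki, \emph{Simple equivariant \Cs-algebras whose full and reduced crossed products coincide}, J. Noncommut. Geom. 13 (2019), 1577--1585.
\bibitem{Suzsf} Y.~Suzuki, \emph{Every countable group admits amenable actions on stably finite simple \Cs-algebras}, arXiv:2204.04480.
\bibitem{SuzP} Y.~Suzuki, \emph{Amenable actions on finite simple \Cs-algebras arising from flows on Pimsner algebras}, arXiv:2305.13056.
\bibitem{SuzF} Y.~Suzuki, \emph{Free groups amenably act on unital simple AF-algebras}, arXiv:2610.01460.
\end{thebibliography}
\end{document}
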